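\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem*{claimx}{Claim}
\theoremstyle{plain}
\newtheorem*{thmx}{Theorem \ref{main}}
\newtheorem*{corx}{Corollary \ref{collapse}}
\newtheorem*{thmy}{Theorem \ref{example}}

\def\tree{{}^{\omega>}2}
\def\wtree{{}^{\omega>}\omega}
\def\coc{{}^{\frown}}
\def\la{\langle}
\def\ra{\rangle}
\def\F{\mathcal F}
\def\op{\mathsf o}
\def\dcl{\operatorname{dcl}}

\title{SOP$_1$, SOP$_n$, and antichain tree property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Ahn and Kim showed that a theory having SOP$_1$ but not SOP$_2$ would have the antichain tree property (ATP). We prove that SOP$_2$ can be replaced by SOP$_n$ for any $n$: a theory having SOP$_1$ either has ATP or has SOP$_n$ for all $n$.

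So the SOP$_n$ hierarchy collapses inside the class of NATP theories. In particular, an NTP$_2$ theory is either simple or has SOP$_n$ for all $n$, which answers a question of Chernikov.

It also follows that SOP$_1$, the bizarre tree property, the comb tree property and ATP coincide for NSOP$_n$ theories. In the last section we show that no two of them coincide in general.
\end{abstract}

\maketitle

\section{Introduction}

Non-simple theories are classified by two kinds of configurations. Tree properties such as SOP$_1$, SOP$_2$ and TP$_2$ describe which instances of a formula are consistent together. The strong order properties SOP$_n$ ($n\ge3$) of Shelah \cite{Sh96} ask for a definable relation with an infinite chain and no cycle of length $n$. This paper is about how the two kinds interact.

The antichain tree property (ATP) was introduced by Ahn and Kim \cite{AK}, who showed that it implies both SOP$_1$ and TP$_2$. Their main theorem \cite[Theorem 4.9]{AK} says that a formula having SOP$_1$ has ATP, unless some conjunction of it has SOP$_2$. For theories, this gives
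\[
\text{SOP}_1\ \text{ and }\ \text{NSOP}_2\quad\Longrightarrow\quad\text{ATP}.\tag{$*$}
\]
Later Mutchnik \cite{Mut22} proved that SOP$_1$ and SOP$_2$ are equivalent for theories, and Chernikov \cite{Che26} proved the same for SOP$_2$ and SOP$_3$. Hence $(*)$ holds vacuously, even with NSOP$_3$ in place of NSOP$_2$. From NSOP$_4$ on, the statement is not vacuous, since there are SOP$_3$ theories which are NSOP$_4$.

It has been open whether such a theory must even have TP$_2$. Chernikov \cite[Problem 3.16]{Che14} asked whether the SOP$_n$ hierarchy collapses inside NTP$_2$. Mutchnik \cite{Mut26} obtained the collapse from an unproved hypothesis on the real-valued SOP$_r$ hierarchy. Bailetti \cite{Bai} asked whether every SOP$_3$ theory without the strict order property (SOP) has PM$^{(2)}$, a property which implies ATP. He verified this for many examples and for normal free amalgamation theories, and he derived it for NSOP$_n$ theories from Mutchnik's hypothesis. We prove $(*)$ at every level of the hierarchy, with no additional hypothesis.

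\begin{thmx}
Let $3\le n<\omega$. If $T$ has SOP$_1$ and is NSOP$_n$, then $T$ has ATP.
\end{thmx}

\begin{corx}
An NATP theory is either NSOP$_1$ or has SOP$_n$ for all $n\geq 3$. An NTP$_2$ theory is either simple or has SOP$_n$ for all $n\geq3$.
\end{corx}

Theorem \ref{main} is a statement about theories, and it does not replace the formula-level theorem of \cite{AK}. It also falls short of Bailetti's question in two ways: we do not weaken NSOP$_n$ to NSOP, and we obtain ATP rather than PM$^{(2)}$.

The paper is organized as follows.

In Section 2, we recall the definitions and the facts that we use.

In Section 3, we fix a witness $R$ of SOP$_3$ and regard an $R$-chain as a line on which $R$ defines intervals, as in \cite{KRS}. Using NSOP$_n$, we find a set $R(x,d)$ that alternately meets and avoids these intervals. The argument is modeled on Shelah's proof that an unstable NSOP theory has the independence property \cite{Sh90}, with cycles of complete types in place of a single formula.

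In Section 4, we construct an antichain tree. We ask whether $R(x,d)$ can avoid an interval while meeting the intervals nested inside it, and we obtain ATP from either answer. A case division on the consistency of a partial type also drives the proof in \cite{Che26}. To keep the formula fixed during the construction, we use a coloring argument of the kind in \cite[Lemma 2.16]{DS} and \cite[Theorem 4.9]{AK}.

In Section 5, we turn to two properties lying between SOP$_1$ and ATP. These are the bizarre tree property (BTP) of Kruckman and Ramsey \cite{KR} and the comb tree property (CTP) of Mutchnik \cite{Mut22} and Hanson \cite{Han23}. Whether they differ from each other or from ATP was left open (see \cite{Han25}). By Theorem \ref{main} they agree with ATP in NSOP$_n$ theories. In general, BTP is just the conjunction of SOP$_1$ and TP$_2$, and we have the following.

\begin{thmy}
There is an $\omega$-categorical NATP theory having CTP.
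\end{thmy}

\medskip

Throughout, $T$ is a complete theory and we work in a monster model of $T$. We write $\unlhd$, $\wedge$ and $<_{lex}$ for the tree order, the meet and the lexicographic order on $\wtree$. We write $X+Y$ and $\sum_{s\in L}X_s$ for concatenations of sequences. A tuple taken from a sequence is always listed in increasing order of indices, and $\bar u<\bar v$ means that all of $\bar u$ comes before all of $\bar v$.

\section{Tree properties and cycles}

We begin with the definitions. Those of SOP$_1$, SOP$_2$ and TP$_2$ can be found in \cite{AK}.

\begin{defn}
\begin{enumerate}
\item[(i)] A formula $\varphi(x,y)$ has \emph{ATP} if there is $\la a_\eta\ra_{\eta\in\tree}$ such that $\{\varphi(x,a_\eta):\eta\in A\}$ is consistent for every antichain $A$, and $\{\varphi(x,a_\eta),\varphi(x,a_\nu)\}$ is inconsistent whenever $\eta\lhd\nu$.
\item[(ii)] For $n\ge3$, a formula $R(x,y)$ has \emph{SOP$_n$} if there is $\la c_i\ra_{i<\omega}$ with $\models R(c_i,c_j)$ for all $i<j$, and $R(x_0,x_1)\wedge\dots\wedge R(x_{n-1},x_0)$ is inconsistent.
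\end{enumerate}
A theory has one of these properties if some formula does. Otherwise it is NATP or NSOP$_n$, respectively.
\end{defn}

The formula in (i) may contain parameters, since they can be appended to each $a_\eta$. By compactness, it is enough to find the trees of every finite height.

\begin{fact}\label{facts}
\begin{enumerate}
\item[(i)] \cite[Propositions 4.4 and 4.6]{AK} ATP implies SOP$_1$ and TP$_2$.
\item[(ii)] \cite{Mut22,Che26} For theories, SOP$_1$, SOP$_2$ and SOP$_3$ are equivalent.
\item[(iii)] \cite{Sh90} A non-simple theory has TP$_1$ (equivalently, SOP$_2$) or TP$_2$.
\end{enumerate}
\end{fact}

We use NSOP$_n$ only through the following standard consequence.

\begin{lemma}\label{cycle}
Suppose $T$ is NSOP$_n$. Let $\la e_t\ra_{t<\omega}$ be a $C$-indiscernible sequence of possibly infinite tuples. Then there are $e^0,\dots,e^{n-1}$ such that $e^je^{j+1}\equiv_Ce_0e_1$ for all $j$, where the indices are taken modulo $n$.
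\end{lemma}

\begin{proof}
Otherwise, by compactness, some $\rho(x,y,c)\in\operatorname{tp}(e_0e_1/C)$ has no cycle of length $n$. Then $\rho(x,y,z)\wedge z=z'$, as a relation between $xz$ and $yz'$, has SOP$_n$.
\end{proof}

\section{Alternation along a witness of SOP$_3$}\label{alt}

In this section and the next, we assume that $R(x,y)$ has SOP$_3$. We fix an indiscernible sequence $I=\la c_i\ra_{i\in\mathbb Q}$ with $\models R(c_i,c_j)$ for all $i<j$. For $k$-tuples $\bar u$ and $\bar v$, the ``interval'' between them is
\[
J(x;\bar u,\bar v):=\bigwedge_{i<k}\big(R(u_i,x)\wedge R(x,v_i)\big).
\]

\begin{defn}
\begin{enumerate}
\item[(i)] A formula $\chi(x)$ with parameters \emph{meets} a sequence $X$ if $\chi(x)\wedge J(x;\bar u,\bar v)$ is consistent for all $k\ge1$ and all $k$-tuples $\bar u<\bar v$ from $X$.
\item[(ii)] A \emph{stage} is a pair $S=(B,\F)$. Here $B$ is a countable set over which $I$ is indiscernible, and $\F$ is a countable set of formulas $\chi(x)$ over $B$, including $x=x$, each of which meets $I$.
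\item[(iii)] An \emph{$S$-sequence} is a sequence, indexed by any linear order, each of whose finite subsequences has the same type over $B$ as the subsequences of $I$ of that length.
\end{enumerate}
We write $(B,\F)\le(B',\F')$ if $B\subseteq B'$ and $\F\subseteq\F'$.
\end{defn}

The pair $(\emptyset,\{x=x\})$ is a stage, because any $c_i$ between $\bar u$ and $\bar v$ realizes $J(x;\bar u,\bar v)$. The union of an increasing $\omega$-sequence of stages is a stage.

For the rest of this section we fix a stage $S=(B,\F)$.

\begin{defn}
A \emph{color} of $S$ is a pair $\lambda=(\chi,k)$ with $\chi\in\F$ and $1\le k<\omega$. For $k$-tuples $\bar u,\bar v$ put
\[
\delta_\lambda(y;\bar u,\bar v):=\neg\exists x\big(\chi(x)\wedge R(x,y)\wedge J(x;\bar u,\bar v)\big).
\]
Let $d$ be a tuple of the sort of $y$, and let $X$ be a sequence.
\begin{enumerate}
\item[(i)] $d$ is \emph{$\lambda$-closed on $X$} if $\models\delta_\lambda(d;\bar u,\bar v)$ for all $\bar u<\bar v$ from $X$.
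\item[(ii)] $d$ is \emph{open on $X$} if $\models\neg\delta_\mu(d;\bar u,\bar v)$ for all colors $\mu$ and all $\bar u<\bar v$ from $X$. Equivalently, $\chi(x)\wedge R(x,d)$ meets $X$ for every $\chi\in\F$.
\end{enumerate}
\end{defn}

A stage has only countably many colors. We put $\varepsilon=(x=x,\,1)$.

\begin{defn}
A \emph{word} is a linearly ordered sequence $w=\la w_s\ra_{s\in L}$, each of whose letters is a color or the symbol $\op$. We say that $d$ \emph{has $w$ on} $\sum_{s\in L}X_s$ if $d$ is open on $X_s$ whenever $w_s=\op$, and $d$ is $w_s$-closed on $X_s$ whenever $w_s$ is a color. The word $w$ is \emph{realizable} if on every $S$-sequence of the form $\sum_{s\in L}X_s$, some $d$ has $w$.
\end{defn}

\begin{rmk}\label{words}
The conditions saying that $y$ has $w$ on $\sum_sX_s$ form a set of formulas in $y$. Whether a finite subset of them is consistent depends only on the relative positions of the terms involved, and not on the $S$-sequence. So $w$ is realizable as soon as each finite set of conditions can be satisfied on some $S$-sequence. In particular:
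\begin{enumerate}
\item[(i)] a word is realizable if and only if all its finite subwords are;
\item[(ii)] writing a letter twice in a row preserves realizability.
\end{enumerate}
\end{rmk}

\begin{lemma}\label{start}
The word $\la\op,\varepsilon\ra$ is realizable.
\end{lemma}

\begin{proof}
By Remark \ref{words}, it is enough to show that $c_0$ has this word on $\la c_i\ra_{i<0}+\la c_i\ra_{i>0}$.

Let $\chi\in\F$, let $\bar u<\bar v$ be from $\la c_i\ra_{i<0}$, and choose a term $c$ of $I$ before $\bar u$. Since $\chi$ meets $I$, the formula $\chi(x)\wedge J(x;c\bar u,\bar vc_0)$ is consistent. It implies $\chi(x)\wedge R(x,c_0)\wedge J(x;\bar u,\bar v)$. So $c_0$ is open on the first part.

If $i>0$, then $R(x,c_0)\wedge R(c_i,x)$ is inconsistent, as a realization would form a $3$-cycle with $c_0$ and $c_i$. So $c_0$ is $\varepsilon$-closed on the second part.
\end{proof}

Thus $R(x,c_0)$ passes from open to closed. The next lemma gives a passage in the opposite direction.

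\begin{lemma}\label{reverse}
Suppose $T$ is NSOP$_n$. If $w\coc\la\op,\varepsilon\ra$ is realizable, then $w\coc\la\lambda,\op,\varepsilon\ra$ is realizable for some color $\lambda$.
\end{lemma}

\begin{proof}
Let $w=\la w_s\ra_{s\in L}$. Take an $S$-sequence
\[
H+M_0+M_1+\cdots+Z,\qquad H=\textstyle\sum_{s\in L}H_s,
\]
in which every $H_s$, every $M_t$ ($t<\omega$) and $Z$ have order type $\omega$. For each $t$, choose $d_t$ which has $w$ on $H$, is open on $M_0+\dots+M_t$, and is $\varepsilon$-closed on $M_{t+1}+\dots+Z$. Then for all $t<t'$,
\begin{enumerate}
\item[(a)] $H+M_t+M_{t'}+Z$ is an $S$-sequence,
\item[(b)] $d_t$ has $w$ on $H$ and is $\varepsilon$-closed on $Z$,
\item[(c)] $d_t$ is $\varepsilon$-closed on $M_{t'}$, and $d_{t'}$ is open on $M_t$.
\end{enumerate}
These conditions are expressed by sets of formulas over $C=BHZ$. By Ramsey's theorem and compactness, we may assume that $\la M_td_t\ra_{t<\omega}$ is $C$-indiscernible.

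Lemma \ref{cycle} gives $N_jd^j$ for $j<n$ with
\[
N_jd^jN_{j+1}d^{j+1}\equiv_CM_0d_0M_1d_1\qquad(j\bmod n).
\]
Put $d=d^0$. By (b), $d$ has $w$ on $H$ and is $\varepsilon$-closed on $Z$. By (c), it is $\varepsilon$-closed on $N_1$ and open on $N_{n-1}$.

Call $j$ \emph{closed} if, for some color $\lambda$, $d$ is $\lambda$-closed on an infinite subsequence of $N_j$. Then $1$ is closed and $n-1$ is not. So there is $1\le j\le n-2$ such that $j$ is closed and $j+1$ is not. Fix a color $\lambda$ and an infinite $X\subseteq N_j$ on which $d$ is $\lambda$-closed.

Let $\Lambda$ be a finite set of colors. By Ramsey's theorem, there is an infinite $Y\subseteq N_{j+1}$ such that for each $\mu\in\Lambda$, the truth value of $\delta_\mu(d;\bar u,\bar v)$ is the same for all $\bar u<\bar v$ from $Y$. Since $j+1$ is not closed, this value is always false. By (a), $H+X+Y+Z$ is an $S$-sequence. On it, $d$ satisfies all the conditions of $w\coc\la\lambda,\op,\varepsilon\ra$, except possibly those on $Y$ for colors outside $\Lambda$. As $\Lambda$ was arbitrary, the word is realizable by Remark \ref{words}.
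\end{proof}

We have no control over the color $\lambda$ in Lemma \ref{reverse}. We make up for this by applying the lemma $\omega_1$ times.

\begin{prop}\label{alternation}
Suppose $T$ is NSOP$_n$. Then there is a color $\lambda$ of $S$ such that every finite word $\la\op,\lambda,\op,\lambda,\dots,\op,\lambda\ra$ is realizable.
\end{prop}

\begin{proof}
We choose colors $\lambda_\alpha$ for $\alpha<\omega_1$. Let $w^\alpha$ be the concatenation of the words $\la\op,\lambda_\beta\ra$ for $\beta<\alpha$. We require that $w^\alpha\coc\la\op,\varepsilon\ra$ be realizable for every $\alpha$.

For $\alpha=0$ this is Lemma \ref{start}, and at limits it follows from Remark \ref{words}(i). Suppose it holds for $\alpha$. Then $w^\alpha\coc\la\op,\op,\varepsilon\ra$ is realizable by Remark \ref{words}(ii). Applying Lemma \ref{reverse} to $w^\alpha\coc\la\op\ra$, we get $\lambda_\alpha$ such that $w^\alpha\coc\la\op,\lambda_\alpha,\op,\varepsilon\ra$ is realizable.

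There are countably many colors, so some $\lambda$ equals $\lambda_\alpha$ for infinitely many $\alpha$. Each word in the statement is then a subword of some $w^\alpha$.
\end{proof}

\section{Construction of an antichain tree}

Proposition \ref{alternation} concerns intervals lying side by side. In this section we consider intervals nested in one another.

\begin{defn}
Let $\lambda=(\chi,k)$ be a color of a stage $S$. We say that $S$ \emph{splits with $\lambda$} if for every $S$-sequence $X^-+Y+X^+$ there is $d$ such that
\begin{enumerate}
\item[(i)] $d$ is open on $Y$, with respect to $S$,
\item[(ii)] $\models\delta_\lambda(d;\bar u,\bar v)$ for all $k$-tuples $\bar u$ from $X^-$ and $\bar v$ from $X^+$.
\end{enumerate}
We say that $S$ \emph{splits} if it splits with one of its colors.
\end{defn}

If a stage does not split, then we find ATP in the variable $y$.

\begin{prop}\label{nosplit}
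Suppose $T$ is NSOP$_n$. If some stage does not split, then $T$ has ATP.
\end{prop}

\begin{proof}
Let $S=(B,\F)$ be such a stage, and let $\lambda=(\chi,k)$ be given by Proposition \ref{alternation}. For $m$-tuples $\bar p$ and $\bar q$, let $\theta_m(y;\bar p,\bar q)$ be the conjunction of the formulas $\delta_\lambda(y;\bar u,\bar v)$, where $\bar u$ and $\bar v$ range over the $k$-subtuples of $\bar p$ and of $\bar q$, respectively.

Since $S$ does not split with $\lambda$, compactness gives $m\ge k$ and a formula $\gamma(y;\bar r)$ over $B$ with the following two properties. It is a finite conjunction of formulas $\neg\delta_\mu(y;\bar u,\bar v)$, with $\bar u<\bar v$ subtuples of the $m$-tuple $\bar r$. And
\[
\theta_m(y;\bar p,\bar q)\wedge\gamma(y;\bar r)\ \text{ is inconsistent for all $m$-tuples }\bar p<\bar r<\bar q\text{ from }I.\tag{$\dagger$}
\]

We choose nonempty open intervals $K_\eta$ of $I$ for $\eta\in\tree$, starting with $K_{\la\ra}=I$. Given $K_\eta$, choose inside it $m$-tuples $\bar r_\eta,\bar p_\eta,\bar q_\eta$ and the next two intervals so that
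\[
\bar r_\eta<\bar p_\eta<K_{\eta\coc\la0\ra}<K_{\eta\coc\la1\ra}<\bar q_\eta .
\]
Put $\psi_\eta(y):=\gamma(y;\bar r_\eta)\wedge\theta_m(y;\bar p_\eta,\bar q_\eta)$.

If $\eta\lhd\nu$, then $\bar p_\eta<\bar r_\nu<\bar q_\eta$. So $\psi_\eta\wedge\psi_\nu$ is inconsistent by $(\dagger)$.

Let $\eta_0<_{lex}\dots<_{lex}\eta_{l}$ be an antichain. Then $K_{\eta_0}<\dots<K_{\eta_l}$, so
\[
\bar r_{\eta_0}+\bar p_{\eta_0}\bar q_{\eta_0}+\dots+\bar r_{\eta_l}+\bar p_{\eta_l}\bar q_{\eta_l}
\]
is an $S$-sequence. By the choice of $\lambda$, some $d$ is open on each $\bar r_{\eta_i}$ and $\lambda$-closed on each $\bar p_{\eta_i}\bar q_{\eta_i}$. This $d$ realizes every $\psi_{\eta_i}$. Hence $\gamma\wedge\theta_m$ has ATP.
\end{proof}

If every stage splits, then we find ATP in the variable $x$. First we fix the color.

\begin{lemma}\label{dense}
Suppose every stage splits. Then there are a stage $S_*$ and a color $\lambda_*$ of $S_*$ such that for every stage $S\ge S_*$, some stage $S'\ge S$ splits with $\lambda_*$.
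\end{lemma}

\begin{proof}
Suppose not. Then for each stage $S$ and each color $\lambda$ of $S$, there is $S^\lambda\ge S$ such that no stage above or equal to $S^\lambda$ splits with $\lambda$. Each stage has countably many colors. So by bookkeeping we can build $S_0\le S_1\le\cdots$ such that for every color $\lambda$ of any $S_i$, there is $j\ge i$ with $S_{j+1}=S_j^\lambda$.

The union of the $S_i$ is a stage, so it splits with one of its colors $\lambda$. But $\lambda$ is a color of some $S_i$, so the union extends some $S_j^\lambda$. This is a contradiction.
\end{proof}

\begin{prop}\label{split}
If every stage splits, then $T$ has ATP.
\end{prop}

\begin{proof}
Let $S_*$ and $\lambda_*=(\chi_*,k)$ be as in Lemma \ref{dense}. In the following claim we identify equivalent formulas.

\begin{claimx}
Let $h<\omega$ and let $S=(B,\F)\ge S_*$ be a stage. Then there are a stage $S'=(B',\F')\ge S$, finite sequences $U,V$ in $B'$, and for each $\eta\in{}^{h>}2$ a tuple $d_\eta$ in $B'$ and $k$-tuples $\bar u_\eta$ from $U$ and $\bar v_\eta$ from $V$, such that the following hold with $\psi_\eta(x):=R(x,d_\eta)\wedge J(x;\bar u_\eta,\bar v_\eta)$.
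\begin{enumerate}
\item[(a)] $U+I+V$ is an $S$-sequence.
\item[(b)] $\models\delta_{\lambda_*}(d_\eta;\bar u_\nu,\bar v_\nu)$ whenever $\eta\lhd\nu$.
\item[(c)] $\chi\wedge\bigwedge_{\eta\in A}\psi_\eta\in\F'$ for every $\chi\in\F$ and every antichain $A\subseteq{}^{h>}2$.
\end{enumerate}
\end{claimx}

\begin{proof}[Proof of the claim]
We use induction on $h$, for all $S$ at once. If $h=0$, take $S'=S$ and $U=V=\emptyset$.

Assume the claim for $h$, and let $S\geq S_*$ be given. Choose $S_1\ge S$ which splits with $\lambda_*$. Apply the induction hypothesis to $S_1$, obtaining $S_2$, $U_0$, $V_0$ and a tree, which we index by the nodes $\la0\ra\coc\eta$. Apply it again to $S_2$, obtaining $S_3$, $U_1$, $V_1$ and a tree, which we index by the nodes $\la1\ra\coc\eta$. Write $S_i=(B_i,\F_i)$. It remains to define the root.

Choose $k$-tuples $\bar u,\bar v$ such that $Y=\bar u+I+\bar v$ is an $S_3$-sequence. Since $U_1,V_1$ lie in $B_3$, replacing $I$ by $Y$ in $U_1+I+V_1$ again gives an $S_2$-sequence. Since $U_0,V_0$ lie in $B_2$, it follows in the same way that
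\[
(U_0+U_1)+Y+(V_1+V_0)
\]
is an $S_1$-sequence. Put $U=U_0+U_1+\bar u$ and $V=\bar v+V_1+V_0$. Then (a) holds.

As $S_1$ splits with $\lambda_*$, there is $d$ such that
\begin{enumerate}
\item[(1)] $\models\delta_{\lambda_*}(d;\bar u_\nu,\bar v_\nu)$ for every node $\nu$ of the two trees,
\item[(2)] $\chi(x)\wedge R(x,d)\wedge J(x;\bar u,\bar v)$ meets $I$ for every $\chi\in\F_1$.
\end{enumerate}
Indeed, (2) holds because $d$ is open on $Y$ with respect to $S_1$, and for $\bar u'<\bar v'$ from $I$ the formula $J(x;\bar u,\bar v)\wedge J(x;\bar u',\bar v')$ is $J(x;\bar u\bar u',\bar v'\bar v)$.

We may also assume that $I$ is indiscernible over $B':=B_3\bar u\bar vd$. To see this, take a $B'$-indiscernible sequence $I'=\la c'_i\ra_{i\in\mathbb Q}$ realizing the EM-type of $I$ over $B'$. Then (2) holds for $I'$. Since $I$ is indiscernible over $B_3\bar u\bar v$, an automorphism over $B_3\bar u\bar v$ sends $I'$ to $I$. Replacing $d$ by its image preserves (1) and (2).

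Put $(d_{\la\ra},\bar u_{\la\ra},\bar v_{\la\ra})=(d,\bar u,\bar v)$ and
\[
\F'=\F_3\cup\{\chi\wedge\psi_{\la\ra}:\chi\in\F_1\}.
\]
By (2), $S'=(B',\F')$ is a stage. Condition (b) follows from (1) and the induction hypothesis.

For (c), let $\chi\in\F$. If $A=\{\la\ra\}$, use the definition of $\F'$. Otherwise $A=A_0\cup A_1$, where $A_i$ is a possibly empty antichain of nodes extending $\la i\ra$. The induction hypothesis first gives $\chi\wedge\bigwedge_{\eta\in A_0}\psi_\eta\in\F_2$. Applied to this formula, it then gives $\chi\wedge\bigwedge_{\eta\in A}\psi_\eta\in\F_3$. This proves the claim.
\end{proof}

Apply the claim to $S_*$ and consider the formulas $\chi_*\wedge\psi_\eta$ for $\eta\in{}^{h>}2$. By (b), any two of them with distinct comparable indices are inconsistent. By (c), their conjunction over an antichain meets $I$, so it is consistent. They are all instances of $\chi_*(x)\wedge R(x,y)\wedge J(x;\bar z,\bar z')$, and this formula does not depend on $h$. Hence it has ATP.
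\end{proof}

\begin{thm}\label{main}
Let $3\le n<\omega$. If $T$ has SOP$_1$ and is NSOP$_n$, then $T$ has ATP.
\end{thm}

\begin{proof}
By Fact \ref{facts}(ii), $T$ has SOP$_3$, so we can fix $R$ and $I$ as in Section \ref{alt}. If some stage does not split, apply Proposition \ref{nosplit}. Otherwise apply Proposition \ref{split}.
\end{proof}

\begin{cor}\label{collapse}
An NATP theory is either NSOP$_1$ or has SOP$_n$ for all $n\geq 3$. An NTP$_2$ theory is either simple or has SOP$_n$ for all $n\geq3$.
\end{cor}

\begin{proof}
The first statement is Theorem \ref{main}. An NTP$_2$ theory is NATP by Fact \ref{facts}(i). If it is not simple, then it has SOP$_1$ by Fact \ref{facts}(ii) and (iii).
\end{proof}

We close the section with two remarks.

\begin{rmk}
The results of \cite{Mut22,Che26} were used only to reach SOP$_3$. The implication from SOP$_3$ and NSOP$_n$ to ATP does not depend on them.
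\end{rmk}

\begin{rmk}
We do not know whether NSOP$_n$ can be weakened to NSOP in Theorem \ref{main}. Only Lemma \ref{reverse} would need a new proof. The difficulty is that being open is an infinite conjunction, while NSOP reverses a transition for one formula at a time. Any counterexample must have SOP$_n$ for all $n$.
\end{rmk}

\section{Examples between SOP$_1$ and ATP}

We recall two further tree properties.

\begin{defn}
\begin{enumerate}
\item[(i)] An antichain in $\wtree$ is a \emph{descending comb} if $\eta_0\wedge\eta_2\lhd\eta_0\wedge\eta_1$ for all $\eta_0<_{lex}\eta_1<_{lex}\eta_2$ in it. A formula has \emph{CTP} if it has instances indexed by $\wtree$ which are consistent on descending combs and, for some $k$, are $k$-inconsistent on paths.
\item[(ii)] A sequence in $\wtree\setminus\{\la\ra\}$ is \emph{left-leaning} if each term $\eta\coc\la i\ra$ is followed by a proper extension of $\eta\coc\la j\ra$ for some $j\le i$. It is \emph{right-veering} if each term $\eta\coc\la i\ra$ is followed by an extension of $\eta\coc\la j\ra$ for some $j>i$. A formula has \emph{BTP} if it has instances which are consistent on left-leaning sequences and, for some $k$, are $k$-inconsistent on right-veering ones.
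\end{enumerate}
\end{defn}

For theories, it is known \cite{KR,Han23} that
\[
\text{ATP}\ \Rightarrow\ \text{CTP}\ \Rightarrow\ \text{BTP}\ \Rightarrow\ \text{SOP}_1,
\]
and that BTP implies TP$_2$. By Theorem \ref{main}, the four displayed properties are equivalent for NSOP$_n$ theories. We show that each implication is proper in general. For the last one, dense linear orders have SOP$_1$ and are NTP$_2$.

\begin{prop}\label{btp}
A theory has BTP if and only if it has both SOP$_1$ and TP$_2$.
\end{prop}

\begin{proof}
Suppose $T$ has SOP$_1$ and TP$_2$. Take $R$ and $\la c_i\ra_{i\in\mathbb Q}$ as in Section \ref{alt}. Let $\psi(x',e_{\eta,i})$ witness TP$_2$, with $2$-inconsistent rows indexed by $\eta\in\wtree$. Choose rationals with
\[
l_\eta<l_{\eta\coc\la0\ra}<r_{\eta\coc\la0\ra}<l_{\eta\coc\la1\ra}<r_{\eta\coc\la1\ra}<\dots<r_\eta
\]
for all $\eta$. To the node $\eta\coc\la i\ra$ assign the formula
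\[
R(c_{l_\eta},x)\wedge R(x,c_{r_{\eta\coc\la i\ra}})\wedge\psi(x',e_{\eta,i}).
\]
Along a left-leaning sequence, the intervals $(l_\eta,r_{\eta\coc\la i\ra})$ decrease and the rows are distinct. So the formulas are consistent.

Let $\eta\coc\la i\ra$ come before $\nu\coc\la i'\ra$ in a right-veering sequence. If $\nu=\eta$, the two formulas are inconsistent because of $\psi$. Otherwise $\nu\unrhd\eta\coc\la j\ra$ for some $j>i$. Then $r_{\eta\coc\la i\ra}<l_\nu$, and a common realization would give a $3$-cycle of $R$. Hence $T$ has BTP. The converse was recalled above.
\end{proof}

The theory of parametrized dense linear orders has SOP$_1$ and TP$_2$, so it has BTP. It satisfies New Kim's Lemma by \cite{KR}, and CTP contradicts that lemma by \cite[Propositions 1.5 and 3.1]{Han23}. So BTP does not imply CTP.

It remains to separate CTP from ATP. Consider two-sorted structures $(P,C)$ in which $(P,\wedge)$ is a meet-tree and $f:P\times P\to C$ is an arbitrary function. Finite meet-trees have strong amalgamation, so the finite structures of this kind form a uniformly locally finite Fra\"iss\'e class. Let $T_f$ be the theory of its limit. It is $\omega$-categorical and has quantifier elimination.

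We use the following standard facts.

\begin{fact}\label{nip}
\begin{enumerate}
\item[(i)] \cite{Sim} Every meet-tree embeds in a dense meet-tree, and the theory of dense meet-trees is NIP and has quantifier elimination. In a countable NIP theory, all but countably many members of a family of mutually indiscernible sequences are indiscernible over any given finite tuple.
\item[(ii)] \cite{TT} Any family indexed by $\wtree$ has a family locally based on it which is \emph{strongly indiscernible}, that is, indiscernible for the index language $\{\lhd,\wedge,<_{lex}\}$.
\end{enumerate}
\end{fact}

\begin{thm}\label{example}
There is an $\omega$-categorical NATP theory having CTP.
\end{thm}

\begin{proof}
We first show that $T_f$ has CTP. Let $\la p_\eta\ra_{\eta\in\wtree}$ be a copy of the meet-tree $\wtree$ in $P$, and let the $e_\eta\in C$ be distinct. Consider the formulas
\[
x\wedge p_\eta\ne p_\eta\quad\text{and}\quad f(x,x\wedge p_\eta)=e_\eta .
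\]
If $\eta\lhd\nu$, then $x\wedge p_\eta\neq p_\eta$ implies $x\wedge p_\nu=x\wedge p_\eta$. So the formulas for $\eta$ and $\nu$ are inconsistent.

Let $\eta_0<_{lex}\dots<_{lex}\eta_m$ be a descending comb. In the finite structure generated by its parameters, insert a new point $x$ immediately below $p_{\eta_0}$. The points $x\wedge p_{\eta_i}$ are pairwise distinct, and each differs from $p_{\eta_i}$. As $x$ is new, we can define $f(x,x\wedge p_{\eta_i})=e_{\eta_i}$. So the comb is consistent.

Now suppose that $\psi(x,y)$ has ATP in $T_f$. There is a map $\wtree\to\tree$ preserving $\lhd$ and incomparability. So by Fact \ref{nip}(ii) and compactness, $\psi$ has a strongly indiscernible witness indexed by any lexicographically ordered meet-tree we like.

Take a tree with $\omega_1$ pairwise incomparable nodes $\rho_\alpha$. Above each $\rho_\alpha$ put chains $Z_{\alpha,m}$ ($m<\omega$) of order type $\mathbb Z$, in lexicographic order, any two of which meet at $\rho_\alpha$. The $0$-th nodes of all these chains form an antichain. Let $a$ realize $\psi$ on it.

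For fixed $m$, the sequences indexed by $\rho_\alpha+Z_{\alpha,m}$ ($\alpha<\omega_1$) are mutually indiscernible. By Fact \ref{nip}(i), there is one $\alpha$ such that for every $m$, the $P$-coordinates of this sequence are quantifier-free indiscernible in the language $\{\wedge\}$ over the $P$-coordinates of $a$. Let $b_*$ be the tuple at $\rho_\alpha$, and let $Z_m$ be the sequence of tuples on $Z_{\alpha,m}$. The sequence $\la Z_m\ra_{m<\omega}$ is indiscernible over $b_*$. By Ramsey's theorem and compactness, we may assume that it is indiscernible over $ab_*$.

Write $Z_0=\la b_i\ra_{i\in\mathbb Z}$. Let $E$ be the substructure generated by $Z_0$, and let $\tau$ be the automorphism of $E$ with $\tau(b_i)=b_{i+1}$.

\begin{claimx}
$\tau$ fixes every element of $E\cap\dcl(ab_*)$.
\end{claimx}

Indeed, write such an element as a term $t(Z_0)$. Since $Z_0\equiv_{ab_*}Z_1$, we have $t(Z_0)=t(Z_1)$. Since $Z_0$ is indiscernible over $Z_1$, also $t(\tau Z_0)=t(Z_1)$. This proves the claim.

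Let $N$ be the substructure generated by $a$ and $E$. By the choice of $\alpha$, $\tau$ extends to an automorphism of the meet-tree $P(N)$ fixing the $P$-coordinates of $a$. Extend it to $C(N)$ by the identity outside $E$. By the claim, $\tau$ fixes $C(N)\cap\dcl(ab_*)$ pointwise. In particular $\tau(a)=a$.

Let $V_i$ be the meet-tree generated by the $P$-coordinates of $ab_i$. An element $s\in V_0\cap V_1$ can be written as $t(a,b_0)=t'(a,b_1)$ for $\wedge$-terms $t,t'$. By the choice of $\alpha$, we get $s=t(a,b_*)=t(a,b_i)$ for all $i$. So $s\in\dcl(ab_*)$ and $\tau(s)=s$.

Let $N'$ be $N$ with $f$ redefined on $V_1\times V_1$ by
\[
f'(\tau s,\tau s')=\tau f(s,s')\qquad(s,s'\in V_0).
\]
This changes no value on $E$, because $\tau$ is an automorphism of $E$. It changes no value on $V_0\times V_0$ either: if $s,s'\in V_0\cap V_1$, then $\tau$ fixes $s$, $s'$ and $f(s,s')$. Hence, in $N'$, both $ab_0$ and $ab_1$ have the quantifier-free type that $ab_0$ has in $N$.

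Embed $N'$ in the monster model over $E$. By quantifier elimination, the image of $a$ realizes $\psi(x,b_0)\wedge\psi(x,b_1)$. But $b_0$ and $b_1$ have comparable indices, a contradiction. Therefore $T_f$ is NATP.
\end{proof}

\end{document}
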